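\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\title{Non-smoothable topological symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{abstract}
In every sufficiently large even dimension we construct closed topological symplectic manifolds which are not symplectically homeomorphic to any smooth symplectic manifold. The total volume of a $C^0$-symplectic structure can be changed arbitrarily by a modification inside a ball, and the top power of the symplectic class can vanish. We also show that a local $C^0$-limit of symplectic embeddings need not be a global one. These results come from a continuous Hamiltonian loop with non-zero Calabi invariant, which we obtain from arbitrarily dense packings of a piece of hypersurface.
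\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Eliashberg and Gromov, being symplectic is a $C^0$-closed condition on diffeomorphisms. This leads to the following notions, see \cite{BO16,CGZ26}. A homeomorphism between symplectic manifolds is a \textit{symplectic homeomorphism} if near every point it is a uniform limit of symplectic embeddings. A \textit{topological symplectic manifold} is a manifold with an atlas whose transition maps are symplectic homeomorphisms between open subsets of $\R^{2n}$. A basic problem of $C^0$-symplectic topology is whether this definition produces anything besides smooth symplectic manifolds.

In the contact setting, Serraille and Stojisavljevi\'c \cite{SS24} build wild homeomorphisms by squeezing infinitely many maps into a bounded region, and they point out that volume prevents this in the Hamiltonian setting. We show that in high dimensions there is a substitute for squeezing which gets around the volume obstruction, and we use it to solve the above problem in those dimensions.

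\subsection{Smoothability}

We call a topological symplectic manifold \textit{smoothable} if it is symplectically homeomorphic to a smooth symplectic manifold. Symplectic homeomorphisms preserve the Lebesgue measure, so every topological symplectic manifold has a volume. In the smooth closed case it equals $\vol(M,\omega)=\frac{1}{n!}\int_M\omega^n$.

\begin{thm}\label{Thm:Main}
There exists $n_0$ with the following property. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq 2n_0$ and let $v>0$. Then $M$ carries a topological symplectic structure of total volume $v$ which, outside a smoothly embedded closed ball, is the one defined by $\omega$. If $M$ is simply connected and $v\neq\vol(M,\omega)$, this structure is not smoothable.
\end{thm}

For instance, $\mathbb{C}P^n$ carries non-smoothable topological symplectic structures for all large $n$. To our knowledge, no non-smoothable example was previously known in any dimension. The same construction shows that the symplectic class can be degenerate.

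\begin{coro}\label{Coro:Degenerate}
Let $n\geq n_0$ and $q\leq 0$. There exist a closed simply connected topological symplectic $2n$-manifold $X$ and an open subset $X_0\subset X$, on which the structure is defined by a smooth form $\omega$, such that $H^2(X;\R)\to H^2(X_0;\R)$ is an isomorphism and the extension of $[\omega]$ to $X$ satisfies $\langle[\omega]^n,[X]\rangle=q$.
\end{coro}

The closest earlier results are on the rigid side. Cristofaro-Gardiner and Zhang \cite{CGZ26} associated a bi-Lipschitz structure to a topological symplectic manifold and deduced that some topological four-manifolds have no symplectic atlas. Joksimovi\'c \cite{Jok21} proved that spheres of dimension at least four have no atlas with Lipschitz symplectic transition maps. Both papers discuss Hofer's question of whether these spheres are topological symplectic manifolds, see \cite[Problem 41]{MS17}.

\begin{rem}
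The underlying manifolds of our examples also carry smooth symplectic forms, so we do not answer Hofer's question. Corollary \ref{Coro:Degenerate} shows that the inequality $[\omega]^n>0$, which answers it in the smooth case, fails in the $C^0$ setting.
\end{rem}

\subsection{Local and global approximation}

Symplectic homeomorphisms are often defined by asking for one approximating sequence on the whole domain. The two definitions give the same topological symplectic manifolds. Whether they give the same maps has been unclear, see the discussion in \cite[Section 1]{CGZ26}.

\begin{thm}\label{Thm:Local}
Let $n\geq n_0$. There exist a compact convex domain $D\subset\R^{2n}$ with smooth boundary and a symplectic homeomorphism $\psi$, from a neighbourhood of $\partial D$ onto an open subset of $\R^{2n}$, such that $\partial D$ and $\psi(\partial D)$ enclose different volumes. On no neighbourhood of $\partial D$ is $\psi$ a uniform limit of symplectic embeddings.
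\end{thm}

\subsection{Calabi invariant of continuous loops}

Both theorems follow from the next one, with $n_0=m_0+1$.

\begin{thm}\label{Thm:Loop}
There exists $m_0$ such that for every $m\geq m_0$ there are smooth Hamiltonians $G^j:\R^{2m}\times[0,1]\to\R$, supported in a fixed ball, with the following properties:
\begin{enumerate}
\item[1)] $G^j$ converge uniformly to a continuous function $G$ with $G_0=G_1=0$;
\item[2)] their flows converge uniformly to a path of homeomorphisms $\phi_t$ with $\phi_0=\phi_1=\id$;
\item[3)] $\int_0^1\int_{\R^{2m}}G_t\,dz\,dt>0$.
\end{enumerate}
\end{thm}

Thus $\phi_t$ is a continuous Hamiltonian loop in the sense of Oh and M\"uller \cite{OM07}, and in these dimensions the Calabi invariant of a continuous Hamiltonian path is not determined by its endpoint. On the two-dimensional disc it is determined by the endpoint, by a theorem of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS22}.

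\subsection{Dense packings}

The source of flexibility is a statement about smooth maps. Let
$$\Gamma=\{(x,y)\in\R^2~|~x\in\tfrac12\Z\text{ or }y\in\tfrac12\Z\},\qquad Z=(\Gamma\cap[0,1]^2)\times[0,1]^{2m-2}.$$
By a \textit{box} we mean a product of open intervals centered at the origin.

\begin{thm}\label{Thm:Packing}
For every $m\geq m_0$ there exist $c_0>0$ and $\Lambda>1$ such that the following holds. For every integer $u\geq1$ there are a box $\cR\subset\R^{2m}$, which contains $Z$ and has sides at most $\Lambda^u$, and maps $\theta_1,\ldots,\theta_K\in\Ham_c(\cR)$, such that the sets $\theta_i(Z)$ are pairwise disjoint and
$$c_0\,4^u\vol(\cR)\leq K\leq\Lambda^u.$$
\end{thm}

For $m=1$ this is impossible, since $Z$ encloses area. For single Lagrangian tori in dimension at least six, infinite packings follow from Chekanov's classification \cite{Che96}, see \cite{BS24}.

Here is where the dimension enters. We fragment a constant Hamiltonian into a fixed number of layers, each supported in small discs, and we do so in $d$ coordinate planes at once. The amount fragmented grows linearly with $d$. The layers can then be reordered with the help of one further plane, at a cost which does not depend on $d$.

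The proof works with regions under graphs of Hamiltonians, following Lalonde and McDuff \cite{LM95b}. Passing one region by another in an auxiliary plane is the idea behind symplectic folding \cite{LM95a} and Guth's embeddings \cite{Gut08}. To deduce Theorem \ref{Thm:Loop} we use Sikorav's trick \cite{Sik90}, see also \cite{BIP08}, and the commutator estimate of Eliashberg and Polterovich \cite{EP93}. The resulting $m_0$ is very large.

\begin{question}
What is the smallest dimension of a non-smoothable topological symplectic manifold?
\end{question}

\section{Preliminaries}

\subsection{Symplectic homeomorphisms and suspensions}

If open embeddings $\psi_k$ converge uniformly to an open embedding $\psi$, then each compact subset of the image of $\psi$ lies in the image of $\psi_k$ for large $k$, and $\psi_k^{-1}\to\psi^{-1}$ uniformly on it, see \cite[Section 2]{CGZ26}. In particular, symplectic homeomorphisms are closed under composition and inversion.

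We equip $\R^{2n}$ with $\omega_0=d\lambda_0$, $\lambda_0=-\sum y_idx_i$, and define Hamiltonian vector fields by $\omega_0(X_H,\cdot)=-dH$. The flow of $H$ is $\phi_H^t$, and $\phi_H=\phi^1_H$. For compactly supported $H$, the Calabi invariant $\int_0^1\int H_t\,dz\,dt$ depends only on $\phi_H$, see \cite[Chapter 10]{MS17}. The \textit{suspension}
\begin{equation}\label{eq:Suspension}
\Sigma_H(z,t,r)=\big(\phi_H^t(z),\,t,\,r+H_t(\phi_H^t(z))\big)
\end{equation}
preserves $\omega_0+dt\wedge dr$.

\subsection{Action and Viterbo's spectral invariant}

This subsection is used only in Section \ref{Sec:Spheres}. The action function of $g=\phi_H\in\Ham_c(\R^{2n})$ is
$$A_g(z)=\int_0^1\big(H_t-\lambda_0(X_{H_t})\big)(\phi_H^t(z))\,dt.$$
It satisfies $dA_g=\lambda_0-g^*\lambda_0$ and $A_{fg}=A_f\circ g+A_g$. Its values at the fixed points of $g$ form a nowhere dense set $\Spec(g)$, see \cite[Chapter 5]{HZ94}.

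\begin{thm}[\cite{Vit92}]\label{Thm:Viterbo}
There is a function $c^+:\Ham_c(\R^{2n})\to[0,\infty)$, continuous in Hofer's metric, such that:
\begin{enumerate}
\item[1)] $c^+(g)\in\Spec(g)$ and $c^+(fg)\leq c^+(f)+c^+(g)$;
\item[2)] $c^+(\phi_F)=\max F$ if $F$ is autonomous and $C^2$-small;
\item[3)] $\gamma(g)=c^+(g)+c^+(g^{-1})$ tends to zero when $g\to\id$ uniformly with support in a fixed compact set.
\end{enumerate}
\end{thm}

The next argument is borrowed from \cite{BHS21}.

\begin{lemma}\label{Lemma:Action}
For every ball $B\subset\R^{2n}$ there is $b>0$ with the following property. If $g\in\Ham_c(\R^{2n})$ is the identity on $B$ and $\gamma(g)<b/2$, then the constant $a=A_g|_B$ satisfies $|a|\leq\gamma(g)$.
\end{lemma}

\begin{proof}
Take a $C^2$-small function $F\geq0$, supported in $B$, whose only critical values are $0$ and $b=\max F$. For $s\in[0,1]$ we have
$$\Spec(g\phi_F^s)\subset\Spec(g)\cup\{a+sb\},\qquad |c^+(g\phi_F^s)-sb|\leq\gamma(g).$$
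The continuous function $s\mapsto c^+(g\phi_F^s)$ is therefore not constant, so it takes a value outside $\Spec(g)$. For the corresponding $s$ it equals $a+sb$.
\end{proof}

Let $\mathcal G$ be the group of homeomorphisms of $\R^{2n}$ which fix $0$ and are uniform limits of maps $g_k\in\Ham_c(\R^{2n})$ supported in a common compact set. Let $\mathcal N\subset\mathcal G$ consist of those elements for which the $g_k$ can be chosen equal to the identity on a common ball around $0$.

\begin{coro}\label{Coro:Action}
$\mathcal N$ is a normal subgroup of $\mathcal G$. The formula $\mathfrak a(g)=\lim A_{g_k}(0)$, for $g_k$ as above, defines a homomorphism $\mathfrak a:\mathcal N\to\R$ which is invariant under conjugation by $\mathcal G$.
\end{coro}

\begin{proof}
Given two such sequences $g_k,g'_k$ converging to $g$, Lemma \ref{Lemma:Action} applied to $g_k^{-1}g'_l$ shows that $A_{g'_l}(0)-A_{g_k}(0)\to0$ as $k,l\to\infty$. Hence $\mathfrak a$ is well defined. It is additive by the cocycle identity. Suppose that $g_k=\id$ on $B$ and $f_k\to f\in\mathcal G$. Then $f_kg_kf_k^{-1}$ is the identity on $f_k(B)$, with action $A_{g_k}(0)$, and for large $k$ these sets contain a common ball around $0$.
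\end{proof}

\section{Proof of Theorem \ref{Thm:Packing}}

Write $m=d+3$ and $\R^{2m}=W\times\R^2$. The last plane has coordinates $(t,r)$, and $W=(\R^2)^{d+2}$ has planar coordinates $z=(z_*,z_0,\ldots,z_d)$. Distances in $W$ are measured by the maximum of the Euclidean distances in these planes.

\subsection{Regions under graphs}

A \textit{profile} is a smooth function $H:W\times\R\to[0,\infty)$ which vanishes for $t$ outside a compact subset of $(0,1)$. For $\varepsilon>0$ put
$$X_\varepsilon(H)=\{(z,t,r)~|~-\varepsilon<r<H_t(z)\}.$$

\begin{dfn}
We write $H\preceq H'$ if for every $\varepsilon>0$ there is a symplectic embedding $X_\varepsilon(H)\to X_\varepsilon(H')$ which is the identity for $t$ outside a compact subset of $(0,1)$. We write $H\simeq H'$ if $H\preceq H'\preceq H$.
\end{dfn}

This relation is transitive, and it holds whenever $H\leq H'$. Juxtaposition of profiles denotes concatenation in time, from left to right. Thus $HH'$ equals $2H_{2t}+2H'_{2t-1}$. Conjugating embeddings by $(t,r)\mapsto(t/2,2r)$ and by a translation in $t$ shows that $\preceq$ is compatible with concatenation.

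Fix a non-decreasing smooth function $\beta$, equal to $0$ for $t\leq1/3$ and to $1$ for $t\geq2/3$. For a function $H\geq0$ on $W$, let $[H]$ be the profile $\beta'(t)H$. A \textit{reparametrization} of a profile $G$ is a profile $\tau'(t)G_{\tau(t)}$, where $\tau$ is a compactly supported diffeomorphism of $(0,1)$.

\begin{lemma}\label{Lemma:Slide}
Every profile $G$ is equivalent to its reparametrizations, by maps preserving the coordinate $z$. If $H\geq0$ is a function on $W$ with complete flow, then
$$G\,[H]\ \simeq\ G\circ\phi_H^{-\beta(t)}+[H]\ \simeq\ [H]\,(G\circ\phi_H^{-1}),$$
by maps which change $z$ only along the orbits of $H$.
\end{lemma}

\begin{proof}
The inverse of the suspension $\Sigma_{[H]}$ maps $X_\varepsilon(G\circ\phi_H^{-\beta(t)}+[H])$ onto
\begin{equation}\label{eq:Straight}
\{-\varepsilon-[H]<r<G\}.
\end{equation}
A compactly supported diffeomorphism of $(0,1)$ is generated by a compactly supported vector field $v_s(t)\partial_t$, and its cotangent lift is generated by $-rv_s(t)$. Multiply this Hamiltonian by a function of $r$ which equals $1$ for $r\geq0$ and $0$ for $r\leq-\varepsilon/2$. We obtain an area preserving map of the $(t,r)$-plane which is the cotangent lift on $\{r\geq0\}$ and the identity on $\{r\leq-\varepsilon/2\}$. Since $G,H\geq0$, it takes \eqref{eq:Straight} to the same set with $G$ reparametrized.

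So reparametrizing $G$ does not change the equivalence class of $G\circ\phi_H^{-\beta(t)}+[H]$. The case $H=0$ is the first claim. Moving the time support of $G$ into $(0,1/3)$, or into $(2/3,1)$, gives reparametrizations of the two concatenations in the statement.
\end{proof}

We call an application of the displayed relation a \textit{slide}. All autonomous Hamiltonians below have bounded orbits. If $G$ and $H$ Poisson commute, slides give
\begin{equation}\label{eq:Commute}
[G][H]\simeq[G+H]\simeq[H][G].
\end{equation}
In general, induction gives
\begin{equation}\label{eq:Product}
[G_1]\cdots[G_k]\ \simeq\ \beta'(t)\sum_{j=1}^kG_j\circ\phi_{G_{j+1}}^{-\beta(t)}\circ\cdots\circ\phi_{G_k}^{-\beta(t)}.
\end{equation}

\subsection{Cylinder functions}

Let $D(\rho)\subset\R^2$ be the union of the open discs of radius $\rho$ centered at the points of $\Z^2$. We fix the following data, none of which depends on $d$.
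\begin{itemize}
\item Smooth $\Z^2$-periodic functions $\chi,\widetilde\chi:\R^2\to[0,1]$. The first is supported in $D(1/20)$ and equals $1$ on $D(1/30)$. The second is supported in $D(2/5)$ and equals $1$ on $D(1/3)$.
\item A $\Z^2$-periodic function $P\geq0$, supported in $D(1/3)$, whose time-one map is the half-turn on the disc of radius $1/6$ centered at $(1/10,0)$. Then $\phi_P$ displaces $D(1/20)$, and $\phi_P^2$ is the identity on $D(1/20)$. Put $C_0=\max(1,\max P)$.
\item Points $a_1=0,a_2,\ldots,a_p$ which are $1/100$-dense in $\R^2/\Z^2$. Put $\chi_j=\chi(\cdot-a_j)$. Every disc of radius $1/50$ lies in $\{\chi_j=1\}$ for some $j$.
\item A number $0<c\leq1$ with $pc\max|\nabla\chi|\leq1/50$.
\end{itemize}

A \textit{cylinder function of scale} $\ell$ is a function $F=\chi_j(z_i/\ell)$ on $W$, where $0\leq i\leq d$ and $1\leq j\leq p$. To such $F$ we associate
$$\widetilde F=\widetilde\chi(z_i/\ell-a_j),\quad P_F=\ell^2P(z_i/\ell-a_j),\quad U_F=\{z_i/\ell-a_j\in D(1/20)\}.$$
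We call $[AF]$ a \textit{letter} of scale $\ell$ and \textit{amplitude} $A$.

\begin{lemma}\label{Lemma:Conjugation}
Let $F$ be a cylinder function of scale $\ell$. If a function $G\geq0$ and a symplectomorphism $f$ of $W$ are both supported in $U_F$, then
$$[G]\preceq[2C_0\ell^2\widetilde F]\,[G\circ f^{-1}].$$
This takes three slides, along orbits of diameter at most $\ell+2\|f\|_{C^0}$.
\end{lemma}

\begin{proof}
Let $\theta=\phi_{P_F}$. The time-one map of $P_F\circ f^{-1}$ is $f\theta f^{-1}$. Appending two profiles and sliding $[G]$ past them, we get
$$[G]\preceq[G][P_F][P_F\circ f^{-1}]\simeq[P_F][P_F\circ f^{-1}]\,[G\circ(f\theta f^{-1}\theta)^{-1}].$$
Since $\theta$ displaces $U_F$, on $U_F$ we have $f\theta f^{-1}\theta=f\theta^2=f$. Hence the last function is $G\circ f^{-1}$. Both $P_F$ and $P_F\circ f^{-1}$ are at most $C_0\ell^2\widetilde F$, and \eqref{eq:Commute} finishes the proof.
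\end{proof}

\subsection{Changing the scale}

Set
$$L=10^8(16p)^4,\qquad \kappa=\frac{4C_0p^3L^2}{c\,d}.$$
From now on we assume that $d$ is so large that $\kappa\leq(16p)^{-4}$. This defines $m_0$.

We say that a relation involving an amplitude $A$ and a scale $\ell$ is \textit{controlled} if it is obtained by inclusions, reparametrizations and at most $C(1+A/\ell^2)^2$ slides, each along orbits of diameter at most $3\max(1,\ell)$. Here $C$ depends only on $d$.

\begin{lemma}\label{Lemma:Scale}
Let $[AF]$ be a letter of scale $\ell$ with $A\geq d\ell^2$. Then $[AF]\preceq H$, where $H$ is a concatenation of
\begin{enumerate}
\item[1)] $pd$ letters of scale $\ell/L$ and amplitude $2A/d$;
\item[2)] $p$ letters of scale $L\ell$ and amplitude $\kappa A/p$.
\end{enumerate}
The relation is controlled, and the embeddings preserve $z_*$.
\end{lemma}

\begin{proof}
After relabelling, $F$ is a function of $z_0$. Put $\ell'=\ell/L$, $a=cd\ell'^2$ and
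$$G_j=c\,\ell'^2F\sum_{i=1}^d\chi_j(z_i/\ell'),\qquad j=1,\ldots,p.$$
The orbits of $G_j$ have diameter at most $\ell$. Its flow preserves $F$, and it moves each $z_i/\ell'$, $i\geq1$, with speed at most $c\max|\nabla\chi|$. Thus the compositions of flows in \eqref{eq:Product} preserve $F$ and move each $z_i/\ell'$ by at most $1/50$. For every $z$ and every $i\geq1$, some $\chi_j$ equals $1$ on the disc of radius $1/50$ around $z_i/\ell'$. Each $i$ therefore contributes at least $c\ell'^2F$ to the sum in \eqref{eq:Product}, and
$$[aF]\preceq[G_1]\cdots[G_p].$$
With $N=\lceil A/a\rceil\leq2A/a$, we obtain $[AF]\preceq([G_1]\cdots[G_p])^N$.

Next we sort this word. Suppose that each of $G,G'$ is a positive multiple of one of the $G_j$. A slide, followed by Lemma \ref{Lemma:Conjugation} with $f=\phi_{G'}^{-1}$, gives
$$[G][G']\simeq[G'][G\circ\phi_{G'}^{-1}]\preceq[G'][2C_0\ell^2\widetilde F][G].$$
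Since $\widetilde F=1$ on $U_F$, it commutes with all $G_j$, so the extra factors can be collected at the front. Turning $[kG_1]\cdots[kG_p][G_1]\cdots[G_p]$ into $[(k+1)G_1]\cdots[(k+1)G_p]$ takes at most $p^2$ such exchanges. Hence
$$[AF]\preceq[2C_0p^2N\ell^2\widetilde F]\,[NG_1]\cdots[NG_p].$$

We have $NG_j\leq\sum_{i=1}^d\frac{2A}{d}\chi_j(z_i/\ell')$. The summands commute, so \eqref{eq:Commute} produces the letters in 1). We also have $2C_0p^2N\ell^2\leq\kappa A/p$. Each of the discs supporting $\widetilde F$ has radius less than $L\ell/50$, so one of the functions $\chi_j(z_0/L\ell)$ equals $1$ on it. Grouping the discs accordingly, we write $\widetilde F=\sum_j\widetilde F_j$, where the $\widetilde F_j$ have disjoint supports and $0\leq\widetilde F_j\leq\chi_j(z_0/L\ell)$. This produces the letters in 2).

We used at most $CN$ slides, and no Hamiltonian depended on $z_*$.
\end{proof}

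\subsection{Letters of small scale over a thin grid}

For an integer $J\geq1$ choose a smooth function $w_J:\R^2\to[0,1]$ which equals $1$ near $\Gamma$, is supported in the $\frac{1}{10J}$-neighbourhood of $\Gamma$, and satisfies $|\nabla w_J|\leq100J$. We regard it as a function of $z_*$.

\begin{lemma}\label{Lemma:Grid}
If $F$ is a cylinder function of scale $\ell\leq J^{-2}/100$ and $A\geq1$, then there is a controlled relation
$$[AFw_J]\preceq[(4C_0+4)A/J].$$
\end{lemma}

\begin{proof}
Put $a=J\ell^2$. For $k=1,\ldots,J$ let $v_k=\frac{k}{2J}(1,1)$ and $G_k=aFw_J(z_*-v_k)$.

Let $h_k(z_*)$ be a linear Hamiltonian generating the translation by $v_k$. Let $\widehat F$ be a cut-off function of the same variable as $F$, supported in $U_F$ and equal to $1$ near $\supp F$. The time-one map $f_k$ of $\widehat Fh_k$ is supported in $U_F$, moves points by at most $1$, and satisfies $(aFw_J)\circ f_k^{-1}=G_k$. Since $\widetilde F\leq1$ and constants commute with all functions, Lemma \ref{Lemma:Conjugation} gives
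$$[JaFw_J]\preceq[2C_0J\ell^2]\,[G_1]\cdots[G_J].$$

Now apply \eqref{eq:Product}. The orbits of $G_k$ have diameter at most $1$, since $z_*$ cannot cross $\Gamma+v_k$. The compositions of flows move $z_*$ by at most $100J^2a\leq\frac1{10J}$. So the $k$-th summand vanishes unless $z_*$ is within $\frac1{5J}$ of $\Gamma+v_k$. For a given $z_*$ this happens for at most two values of $k$. Hence $[G_1]\cdots[G_J]\preceq[2a]$, and
$$[JaFw_J]\preceq[(2C_0+2)a].$$
Concatenating $\lceil A/Ja\rceil\leq2A/Ja$ copies of this relation proves the claim. The words involved have length at most $CA/\ell^2$, so the relation is controlled.
\end{proof}

\subsection{The packing}

\begin{proof}[Proof of Theorem \ref{Thm:Packing}]
Fix $u\geq1$ and put
$$F=\chi(z_0/100),\quad A=(10^4d^2L^2)^u,\quad J=(16p)^u,\quad B=(4C_0+5)4^{-u}A.$$

\textbf{Construction of an embedding.} Apply Lemma \ref{Lemma:Scale} to $[AF]$, then to each of the resulting letters, and so on, for $u$ generations. All letters which occur have amplitude between $d^{-u}A$ and $A$, and scale between $L^{-u}$ and $100L^u$. In particular, the hypothesis of the lemma always holds. We obtain $[AF]\preceq H$, where $H$ is a concatenation of letters.

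The letters of $H$ whose scale went up exactly $k$ times have scale $100L^{2k-u}$ and total amplitude $\binom uk(2p)^{u-k}\kappa^kA$. We multiply $H$ by $w_J$ and distinguish two cases.
\begin{itemize}
\item The letters with $k\geq u/4$ have total amplitude at most $(4p\kappa^{1/4})^uA\leq4^{-u}A$. We bound each of them by the constant equal to its amplitude.
\item The letters with $k<u/4$ have total amplitude at most $(4p)^uA$ and scale at most $100L^{-u/2}\leq J^{-2}/100$. Lemma \ref{Lemma:Grid} replaces them by constants whose sum is at most $(4C_0+4)4^{-u}A$.
\end{itemize}
Thus $w_JH\preceq[B]$.

Take $\varepsilon=3$. The embedding $X_3([AF])\to X_3(H)$ preserves $z_*$, and $X_3(H)$ coincides with $X_3(w_JH)$ over $\{w_J=1\}$. So over this set it can be composed with the embedding $X_3(w_JH)\to X_3([B])$. Let $O\subset W$ be the interior of $\{w_J=1,\,F=1\}$, let
$$S_A=\{(t,r)~|~-3<t<1,\ -3<r<A\beta'(t)\},$$
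and define $S_B$ in the same way. The composition restricts to a symplectic embedding
$$\Theta:O\times S_A\to W\times S_B$$
which is the identity for $t\leq0$. The numbers of letters, their amplitudes, their scales and their inverse scales are all at most exponential in $u$. Since our relations are controlled, $\Theta$ changes $z$ by at most a number $\rho\geq100$ which is at most exponential in $u$.

\textbf{Construction of the copies of $Z$.} For $v\in(100\Z\cap[-\rho,\rho])^{2d+4}$, the sets
$$Z_v=v+(\Gamma\cap[0,1]^2)\times[0,1]^{2d+2}$$
are pairwise disjoint compact subsets of $O$. There are at least $(\rho/100)^{2d+4}$ of them. The set $S_A$ is an open topological disc of area $A+12$ which contains the square $S=[-2,-1]^2$. Hence there are $\lfloor A/2\rfloor$ maps $\sigma\in\Ham_c(S_A)$ for which the sets $\sigma(S)$ are pairwise disjoint. All the sets $\Theta(Z_v\times\sigma(S))$ are then pairwise disjoint.

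Multiply a Hamiltonian generating $\sigma$ by a cut-off function on $O$ which equals $1$ near $Z_v$ and is supported within distance $1$ of $Z_v$. Push the product forward by $\Theta$ and extend it by zero. Its time-one map takes $Z_v\times S=\Theta(Z_v\times S)$ to $\Theta(Z_v\times\sigma(S))$. Precompose it with a cut-off translation taking $Z$ to $Z_v\times S$. These maps belong to $\Ham_c(\cR)$, where
$$\cR=(-3\rho,3\rho)^{2d+4}\times(-3,3)\times(-B\max\beta',B\max\beta').$$
Their number $K$ and the sides of $\cR$ are at most exponential in $u$. Finally, $K/\vol(\cR)$ is at least a positive constant, depending only on $d$, times $A/B=4^u/(4C_0+5)$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Loop}}

In this section $C$ denotes constants depending only on $m$, and $\|\cdot\|$ is the maximum norm of a function. For each $u$ take $\cR$, $K$ and $\theta_i$ from Theorem \ref{Thm:Packing}. Choose an open neighbourhood $V_u\subset\cR$ of $Z$ such that the sets $\theta_i(V_u)$ are pairwise disjoint.

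\begin{lemma}\label{Lemma:Sikorav}
If a function $E$ is supported in $V_u$, then $\phi_E$ is a product of $4K+1$ time-one maps of autonomous Hamiltonians supported in $5\cR$. One of them has norm $\|E\|/K$, and the others have norm at most $C\Lambda^{2u}$.
\end{lemma}

\begin{proof}
Let $h=\phi_{E/K}$. The product $\prod_i\theta_ih\theta_i^{-1}$ is generated by $\frac1K\sum_iE\circ\theta_i^{-1}$, which has norm $\|E\|/K$. Since $\theta_ih\theta_i^{-1}=[\theta_i,h]h$, this product differs from $h^K=\phi_E$ by a product of $K$ commutators of elements of $\Ham_c(\cR)$.

A cut-off translation $\vartheta$ displaces $\cR$ and is generated by a function of norm at most $C\Lambda^{2u}$ supported in $5\cR$. For $f,g\in\Ham_c(\cR)$ we have $[f,g]=[[f,\vartheta],g]$, and this is a product of four conjugates of $\vartheta^{\pm1}$ in $\Ham_c(5\cR)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Loop}]
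Choose $\delta>0$ with $\Lambda^{(2m+3)\delta}\leq\sqrt2$ and put $u_k=\max(1,\lfloor\delta k\rfloor)$ for $k\geq0$. Choose a decreasing sequence $0<\mu_k\leq2^{-k-3}$ such that $V_{u_k}$ contains the closed $2\mu_k$-neighbourhood of $Z$.

\textbf{A sequence of commuting Hamiltonians.} The only square of level $0$ is $[0,1]^2$. Given a square of level $k$, with side $s_k$, we cut the concentric square of side $(1-2\mu_k)s_k$ into four equal squares. These are the squares of level $k+1$. Then $2^{-k-1}\leq s_k\leq2^{-k}$. A \textit{cube of level} $k$ is a product of $m$ squares of level $k$.

Let $\eta_k:\R^2\to[0,1]$ be smooth, supported in the interiors of the squares of level $k$, and equal to $1$ on the squares of level $k+1$. For $0\leq i\leq m$ put
$$H_{k,i}(z_1,\ldots,z_m)=\prod_{j\leq i}\eta_{k+1}(z_j)\prod_{j>i}\eta_k(z_j).$$
Then $H_{k,m}=H_{k+1,0}$. Since $\{\eta_k,\eta_{k+1}\}=0$, the functions $H_{k,i-1}$ and $H_{k,i}$ Poisson commute. The flow of $H_{k,i}$ preserves each cube of level $k$ and fixes all other points, and $\int\eta_k\geq1/4$. Hence
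\begin{equation}\label{eq:Cantor}
\|\phi_{H_{k,i}}\|_{C^0}\leq C2^{-k},\qquad\int H_{k,i}\,dz\geq4^{-m}.
\end{equation}

\textbf{Short paths between consecutive maps.} Let $E=H_{k,i}-H_{k,i-1}$, so that $\phi_{H_{k,i}}=\phi_E\phi_{H_{k,i-1}}$ and $\|E\|\leq1$. We have $E=\sum_QE_Q$, where $Q$ runs over the cubes of level $k$ and $E_Q$ is supported in the interior of $Q$.

Put $u=u_k$. Identify $Q$ with $[0,1]^{2m}$ by a translation, the dilation by $1/s_k$, and the exchange of the first and the $i$-th planes. This takes the support of $E_Q$ into $V_u$, and it multiplies Hamiltonians by $s_k^{-2}$. Let $\cR_Q$ be the set corresponding to $5\cR$. By Lemma \ref{Lemma:Sikorav}, $\phi_{E_Q}$ is a product of $4K+1$ autonomous maps supported in $\cR_Q$. One of their Hamiltonians has norm at most $1/K$, and the others have norm at most $C\Lambda^{2u}s_k^2$.

The cubes have disjoint interiors, so each $\cR_Q$ meets at most $C\vol(\cR)$ others. We can thus colour the cubes with at most $C\vol(\cR)$ colours so that cubes of the same colour have disjoint sets $\cR_Q$. We treat the cubes of one colour simultaneously, and the colours one after another. This gives a path from $\id$ to $\phi_E$ which is a finite concatenation of autonomous flows. The sum of the norms of their Hamiltonians is at most
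$$C\vol(\cR)\Big(\frac1K+K\Lambda^{2u}s_k^2\Big)\leq C4^{-u_k}+C\Lambda^{(2m+3)u_k}4^{-k}.$$
The path moves points by at most
$$C\vol(\cR)\Lambda^us_k\leq C\Lambda^{(2m+1)u_k}2^{-k}.$$
By the choice of $\delta$, both bounds decay exponentially in $k$. Moreover, all the sets $\cR_Q$, for all $k$, lie in a fixed ball.

\textbf{The loop.} Start with the flow of $H_{0,0}$ and use the above paths to pass successively through all the maps $\phi_{H_{k,i}}$. This is an infinite concatenation of flows of functions $F_1,F_2,\ldots$ with $\sum\|F_j\|<\infty$. Divide $[0,1)$ into consecutive intervals $I_j$ such that $\|F_j\|/|I_j|\to0$. On $I_j$, run the flow of $F_j$ from time $0$ to time $1$, parametrized by a rescaled copy of $\beta$.

The resulting Hamiltonian $G$ is smooth for $t<1$ and tends uniformly to zero as $t\to1$. Its flow $\phi_t$ tends uniformly to the identity, by \eqref{eq:Cantor} and the bound on the paths. Let $G^j$ be equal to $G$ on $I_1\cup\ldots\cup I_j$ and to zero afterwards. Then 1) and 2) hold. For infinitely many $j$, the time-one map of $G^j$ is one of the $\phi_{H_{k,i}}$. The Calabi invariant of a smooth path depends only on its endpoint, so $\int_0^1\int G^j_t\,dz\,dt\geq4^{-m}$ for these $j$. Passing to the limit gives 3).
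\end{proof}

\section{Symplectic areas of spheres}\label{Sec:Spheres}

To rule out smoothings we need the following statement. It is immediate for global limits of symplectic embeddings. In view of Theorem \ref{Thm:Local}, the general case requires an argument.

\begin{prop}\label{Prop:Spheres}
Let $\psi:(M,\omega)\to(M',\omega')$ be a symplectic homeomorphism between smooth symplectic manifolds, not necessarily compact. Then $\psi^*[\omega']$ and $[\omega]$ agree on $\pi_2(M)$.
\end{prop}

\begin{proof}
Let $\iota:S^2\to M$ be smooth. Triangulate $S^2$ so finely that each triangle $\Delta$ is mapped into an open set $U_\Delta$ with two properties: $\psi|_{U_\Delta}$ is a uniform limit of symplectic embeddings, and $\psi(U_\Delta)$ is relatively compact in a Darboux ball $U'_\Delta$.

\textbf{An element of $\mathcal G$ for each edge.} For each vertex $x$, fix a germ of a Darboux parametrization $\epsilon_x:(\R^{2n},0)\to(M,\iota(x))$ and a Darboux chart $\varphi_x$ of $M'$ which sends $\psi(\iota(x))$ to $0$. For an edge $e$ from $x$ to $y$, with adjacent triangles $\Delta_1,\Delta_2$, we make the following choices.
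\begin{itemize}
\item A map $T_e\in\Ham_c(U_{\Delta_1}\cap U_{\Delta_2})$ with $T_e\circ\epsilon_x=\epsilon_y$ as germs. We require that its isotopy moves $\iota(x)$ along $\iota(e)$, and that its Hamiltonian vanishes along this trajectory. To find it, first move the point. Then correct the germ at $\iota(y)$ by a Hamiltonian with small support which vanishes at $\iota(y)$ together with its differential.
\item A Darboux chart $\varphi_e$ defined on $U'_{\Delta_1}$.
\item Maps $\sigma_{e,x},\sigma_{e,y}\in\Ham_c(\R^{2n})$ which agree near $0$ with $\varphi_e\varphi_x^{-1}$ and $\varphi_e\varphi_y^{-1}$.
\end{itemize}
For the reversed edge we use $T_e^{-1}$ and the same remaining data. Define
$$\Psi_e=\sigma_{e,y}^{-1}\circ(\varphi_e\psi T_e\psi^{-1}\varphi_e^{-1})\circ\sigma_{e,x},$$
where the middle factor is extended by the identity. Its germ at $0$ is $\varphi_y\psi T_e\psi^{-1}\varphi_x^{-1}$.

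Fix an oriented triangle $\Delta$ and symplectic embeddings $\psi_k\to\psi$ on $U_\Delta$. For $e\subset\partial\Delta$, replacing $\psi$ by $\psi_k$ gives maps $\Psi_e^k\in\Ham_c(\R^{2n})$ which converge uniformly to $\Psi_e$ and have supports in a common compact set. So $\Psi_e\in\mathcal G$. The composition of the $T_e$ around $\partial\Delta$ is the identity near the image of the initial vertex. Hence, for large $k$, the composition $\Psi^k_\Delta$ of the $\Psi_e^k$ around $\partial\Delta$ is the identity on a ball around $0$ which does not depend on $k$. Its limit $\Psi_\Delta$ belongs to $\mathcal N$.

The oriented boundaries of the triangles of $S^2$, suitably ordered and joined to a base vertex, have trivial product in the fundamental group of the $1$-skeleton. So a product of $\mathcal G$-conjugates of the $\Psi_\Delta$ is the identity, and Corollary \ref{Coro:Action} gives
\begin{equation}\label{eq:Sum}
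\sum_\Delta\mathfrak a(\Psi_\Delta)=0.
\end{equation}

\textbf{Computation of the actions.} For a smooth map $f:\Delta\to M'$ which is $C^0$-close to $\psi\circ\iota$, and an edge $e\subset\partial\Delta$ from $x$ to $y$, put
$$b_e(f)=A_{\sigma_{e,x}}(\varphi_xf(x))-\int_ef^*\varphi_e^*\lambda_0-A_{\sigma_{e,y}}(\varphi_yf(y)).$$
We claim that
$$I_\Delta=\int_\Delta f^*\omega'+\sum_{e\subset\partial\Delta}b_e(f)$$
does not depend on $f$. Let $\lambda'$ be a primitive of $\omega'$ on $U'_\Delta$. By Stokes' theorem, the integrals combine into the integrals of the closed forms $\lambda'-\varphi_e^*\lambda_0$ over the paths $f|_e$. So $I_\Delta$ depends only on the images of the three vertices. We have $d(A_{\sigma_{e,x}}\circ\varphi_x)=\varphi_x^*\lambda_0-\varphi_e^*\lambda_0$. Thus the edge leaving $x$ contributes $\varphi_x^*\lambda_0-\lambda'$ to the differential of $I_\Delta$ with respect to $f(x)$, and the edge entering $x$ contributes the opposite form. This proves the claim.

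The Hamiltonian of $T_e$ vanishes along the trajectory of $\iota(x)$. By the cocycle identity, the action of $\Psi_e^k$ at the point $\varphi_x\psi_k\iota(x)$ is therefore $b_e(\psi_k\iota)$. These points tend to $0$. Summing over $\partial\Delta$ and using $\psi_k^*\omega'=\omega$, we get
$$\mathfrak a(\Psi_\Delta)=I_\Delta-\int_\Delta\iota^*\omega.$$
Finally, compute all the $I_\Delta$ with one smooth map $f:S^2\to M'$ close to $\psi\circ\iota$. The terms $b_e(f)$ cancel in pairs, and \eqref{eq:Sum} becomes $\int f^*\omega'=\int\iota^*\omega$.
\end{proof}

\section{Proof of Theorems \ref{Thm:Main} and \ref{Thm:Local}}

Let $n=m+1$, and take $G^j$, $G$ and $\phi_t$ from Theorem \ref{Thm:Loop}. They are supported in the interior of a closed ball $B_0\subset\R^{2m}$ centered at $0$. Extend the Hamiltonians by zero to all $t\in\R$, and put $\nu=\int\!\!\int G\,dz\,dt>0$. The map
$$\Sigma(z,t,r)=\big(\phi_t(z),\,t,\,r+G_t(\phi_t(z))\big)$$
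is a homeomorphism of $\R^{2n}$. It is the uniform limit of the suspensions \eqref{eq:Suspension} of the $G^j$, so it is a symplectic homeomorphism. Since $\phi_1=\id$, it is the identity outside the column $B_0\times[0,1]\times\R$. Fix $R>\max|G|+3$.

\subsection{Changing the enclosed volume}

\begin{proof}[Proof of Theorem \ref{Thm:Local}]
Let $D\subset\{r\geq0\}$ be a compact convex domain with smooth boundary which contains $B_0\times[0,1]\times[0,R]$. On a thin neighbourhood of $\partial D$, let $\psi$ be equal to $\Sigma$ near $B_0\times[0,1]\times\{0\}$ and to the identity elsewhere. This is a symplectic homeomorphism onto its image. It replaces a flat piece of $\partial D$ by the graph of $G$. So $\psi(\partial D)$ has measure zero and encloses the volume $\vol(D)-\nu$.

Suppose that symplectic embeddings $\psi_k$ converge uniformly to $\psi$ near $\partial D$. Since $H^1(\partial D;\R)=0$, the form $\psi_k^*\lambda_0-\lambda_0$ is exact on $\partial D$. Stokes' theorem, applied to $\lambda_0\wedge\omega_0^{n-1}$, shows that $\psi_k(\partial D)$ encloses the volume $\vol(D)$. On the other hand, around any point not on $\psi(\partial D)$ the winding numbers of $\psi_k|_{\partial D}$ and $\psi|_{\partial D}$ agree for large $k$. So the enclosed volumes converge to $\vol(D)-\nu$, a contradiction.
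\end{proof}

\subsection{Changing the total volume}

\begin{lemma}\label{Lemma:Cube}
There exists $0<\alpha<1$ such that every open coordinate cube $Q\subset\R^{2n}$ carries topological symplectic structures of volumes $(1-\alpha)\vol(Q)$ and $(1+\alpha)\vol(Q)$ which are standard outside a compact subset of $Q$.
\end{lemma}

\begin{proof}
Choose smooth functions $\zeta,s:\R\to[0,1]$ as follows. The function $\zeta$ equals $1$ for $r\leq1$, vanishes for $r\geq R-1$, and satisfies $|\zeta'|\max|G|<1$. The function $s$ equals $1$ for $r\leq R-1$ and vanishes for $r\geq R$. Define
$$\Xi(z,t,r)=\big(s(r)\,\phi_t(z/s(r)),\ t,\ r+\zeta(r)G_t(\phi_t(z))\big),$$
where the first entry is $z$ if $s(r)=0$. On $\{r\leq R-1\}$ the last entry is strictly increasing in $r$, and on $\{r\geq R-1\}$ the map is a level preserving Alexander isotopy. So $\Xi$ is a homeomorphism of $\R^{2n}$. It equals $\Sigma$ for $r\leq1$, and it is the identity for $r\geq R$ and outside the column.

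Let $Y=B_0\times[0,1]\times[1,R]$. Consider two charts: the identity on $\R^{2n}\setminus Y$, and $\Xi$ on $\{r>0\}$. Near each point of their overlap, the transition map is $\Sigma$ or the identity. So they define a topological symplectic structure which is standard outside $Y$. In this structure the volume of $Y$ is the Lebesgue measure of
$$\Xi(Y)=\{(z,t,r)~|~z\in B_0,\ 0\leq t\leq1,\ 1+G_t(z)\leq r\leq R\},$$
which is $\vol(Y)-\nu$.

Conjugating $\Sigma$ by the symplectomorphism $(z,t,r)\mapsto(z,1-t,-r)$ replaces $\phi_t$ and $G_t$ by $\phi_{1-t}$ and $-G_{1-t}$. The same construction then gives $\vol(Y)+\nu$. This proves the lemma for one large cube containing $Y$. The general case follows, since conjugation by translations and dilations preserves the class of symplectic homeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Since $M$ is connected, it contains a smoothly embedded closed ball $B$ with $\vol(M\setminus B)<v$. Consider any topological symplectic structure on $M$ which is given by $\omega$ outside a compact subset of the interior of $B$. By Vitali's covering theorem, any fraction between $0$ and $1/2$ of the volume of $B$ can be filled by finitely many disjoint cubes, each lying in a chart inside the interior of $B$. Applying Lemma \ref{Lemma:Cube} to these cubes, we obtain another such structure. In this way we can multiply the volume of $B$ by any number in $[1-\alpha/2,1+\alpha/2]$. Starting from $\omega$, after finitely many steps we reach the total volume $v$.

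Now assume that $M$ is simply connected, and let $\psi$ be a symplectic homeomorphism from this structure to a smooth symplectic manifold $(M',\omega')$. By the Hurewicz theorem, $H_2(M;\Z)$ is generated by spheres in $M\setminus B$. Proposition \ref{Prop:Spheres}, applied to the restriction of $\psi$ to $M\setminus B$, gives $\psi^*[\omega']=[\omega]$. Since $\psi$ preserves volume,
$$v=\vol(M',\omega')=\frac1{n!}\big|\langle[\omega]^n,[M]\rangle\big|=\vol(M,\omega).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro:Degenerate}]
Take $M=\mathbb{C}P^n$ with a Fubini--Study form $\omega$, and put $v_0=\vol(M,\omega)-q/n!>0$. As above, change the structure inside a ball $B$ so that $B$ has volume greater than $v_0$. By Vitali's theorem there are finitely many disjoint closed round balls, lying in charts inside the interior of $B$, whose total volume is exactly $v_0$. Blow up each of them symplectically in its chart. The result is a closed simply connected topological symplectic manifold $X$.

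Let $X_0$ be the union of $M\setminus B$ and small tubular neighbourhoods of the exceptional divisors. On $X_0$ the structure is defined by a smooth form, and $H^2(X;\R)\to H^2(X_0;\R)$ is an isomorphism. Each blow-up lowers the top power of the symplectic class by $n!$ times the volume of the ball. Hence $\langle[\omega]^n,[X]\rangle=n!(\vol(M,\omega)-v_0)=q$.
\end{proof}

\end{document}
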